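\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainA}{Main Theorem A}
\newtheorem*{mainB}{Main Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bP}{\mathbb{P}}
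\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Ltimes}{\times^{\mathbf{L}}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\RZ}{\mathrm{RZ}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Killing cohomology by blowing up regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a regular domain $R$ of any characteristic and any proper birational map $Y \to \Spec R$, there is a proper birational map $Y' \to Y$ such that $\RG(Y,\cO_Y) \to \RG(Y',\cO_{Y'})$ factors through $R$. The same holds for normal domains with a noncommutative resolution. We also show that on regular schemes of finite dimension every localizing invariant, and the structure sheaf, agrees with its cdh sheafification. Resolution of singularities is not used.
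\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, the singularities of a ring $R$ are measured by the complex $\RG(Y,\cO_Y)$ of one resolution $Y \to \Spec R$. In positive and mixed characteristic resolutions are not known to exist, and one has to work with all proper birational maps $Y \to \Spec R$ at once. These $Y$ are singular, and they can have higher cohomology even when $R$ is regular. Big Cohen-Macaulay algebras give one way to dispose of this cohomology. Bhatt did so using $R^+$ and its $p$-adic completion \cite{Bha12,Bha20}, and Schwede \cite{Sch26} recently obtained a factorization
\[
    R \to \RG(Y,\cO_Y) \to B_R
\]
for every sufficiently functorial assignment $R \mapsto B_R$ of big Cohen-Macaulay algebras. Such factorizations feed into the Brian\c{c}on-Skoda theorems of \cite{MMRS26}.

Passing to $B_R$ leaves the birational class of $R$. It is natural to ask whether blowups alone can kill the cohomology. When $R$ is regular one may take $B_R = R$, and the factorization is the known splitting of $R \to \RG(Y,\cO_Y)$. This gives no control over the complementary summand. Resolution of singularities predicts that this summand dies on a further blowup. Our first result proves the prediction.

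\begin{mainA}[Theorem \ref{thm.Blowups}]
    Suppose $R$ is a regular domain or, more generally, a Noetherian normal domain with a noncommutative resolution (Definition \ref{def.NCR}). For every proper birational map $Y \to \Spec R$ there is a proper birational map $g : Y' \to Y$ such that $g^*$ factors in $D(R)$ as
    \[
        \RG(Y,\cO_Y) \to R \to \RG(Y',\cO_{Y'}).
    \]
\end{mainA}

In particular, the structure sheaf of the Riemann-Zariski space of $R$ has no higher cohomology. Thus regular rings have rational singularities in a sense that makes no reference to a resolution. For singular rings, we deduce that a normal domain with a noncommutative resolution is a birational derived splinter, and that in characteristic zero it has rational singularities. See Corollary \ref{cor.Blowups}.

The method is not tied to the structure sheaf. A second prediction of resolution of singularities is that, on regular schemes, cohomology theories do not change when one forces them to satisfy descent for blowups. We prove this for all localizing invariants.

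\begin{mainB}[Theorem \ref{thm.Cdh}, Corollary \ref{cor.Cdh}]
    Suppose $R$ is a regular ring of finite Krull dimension and $E$ is a localizing invariant of $R$-linear stable $\infty$-categories. Then
    \[
        E(R) \to (L_{\cdh}E)(R)
    \]
    is an equivalence. Moreover, $H^i(X,\cO_X) \cong H^i_{\cdh}(X,\cO)$ for all $i$ and all regular Noetherian schemes $X$ of finite dimension.
\end{mainB}

This applies, for example, to Hochschild, cyclic and topological Hochschild homology. Neither theorem assumes that $R$ is excellent, contains a field, or is unramified.

Several special cases were known. In characteristic zero, the statements about regular varieties follow from Hironaka's theorems; see \cite{CHSW08} for cdh descent. Chatzistamatiou and R\"ulling proved that $R^i\pi_*\cO_Y = 0$ for $i>0$ when $\pi$ is a projective birational map between excellent schemes that are \emph{both} regular \cite{CR11,CR15}. We recover this, for proper maps and without excellence. Elmanto and Morrow proved that Zariski and cdh cohomology of $\cO$ and $\Omega^j$ agree on regular $\mathbb{F}_p$-schemes \cite{EM23}. Their method uses a presentation lemma for smooth schemes, which has no counterpart for ramified regular local rings. As far as we know, both theorems are new for such rings already for the structure sheaf. For algebraic $K$-theory, Main Theorem B follows from \cite{KST18}. Finally, Stafford and Van den Bergh showed in characteristic zero that centers of homologically homogeneous algebras have rational singularities \cite{SVdB08}. Dao, Iyama, Takahashi and Vial studied the same problem for arbitrary noncommutative resolutions, and settled it for surfaces and for certain graded isolated singularities \cite{DITV15}.

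\subsection{The method and its sources}

For $\pi : Y \to \Spec R$ as above and $R$ regular, the functor $\pi^*\pi_*$ preserves perfect complexes, and it agrees with the identity over a dense open set. Both functors act on Hochschild homology, which contains $\RG(Y,\cO_Y)$ as a summand. The first acts through $R$. We show that after blowing up, their difference is a sum of functors that pass through Cartier divisors, and that such functors act by zero on the summand.

The idea of comparing the diagonal with $Y \times_R Y$ is due to Chatzistamatiou and R\"ulling. They use cycle classes, for which they need $Y$ to be regular. Our use of blowups to make sheaves perfect is modeled on Kerz and Strunk \cite{KS17}, following Raynaud and Gruson \cite{RG71}. Testing descent against the $K$-theory of coherent sheaves, as we do in Section \ref{sec.Cdh}, goes back to Gillet \cite{Gil84} and Gillet and Soul\'e \cite{GS96}. The theorem of \cite{Sch26} motivates our results but is not used to prove them.

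\section{Preliminaries}

Throughout, $R$ is a Noetherian ring and $\Sch_R$ is the category of separated $R$-schemes of finite type. A \emph{projective} $R$-scheme is a closed subscheme of some $\bP^n_R$. Derived categories are regarded as stable $\infty$-categories. Birational maps are between integral schemes, and a \emph{blowup} of an integral scheme is the blowup of a nonzero coherent ideal. It is \emph{$U$-admissible} if its center misses the open set $U$. A composition of $U$-admissible blowups is again one, and a proper birational map that is an isomorphism over $U$ is dominated by one \cite{RG71}.

\subsection{Kernels}

Suppose $Y \subseteq \bP^n_R$ is projective and $T$ is a quasi-compact separated $R$-scheme. We write
\[
    \cK(Y,T) := \Fun_R(\Perf Y, \Perf T)
\]
for the stable $\infty$-category of exact $R$-linear functors. By \cite[Theorem 1.2]{BFN10}, sending $\cF$ to $q_*(p^*(-)\otimes \cF)$ identifies $\Dqc(Y \Ltimes_R T)$ with the category of $R$-linear colimit preserving functors $\Dqc(Y) \to \Dqc(T)$. Here $p,q$ are the projections from the derived fiber product. So we view $\cK(Y,T)$ as a full subcategory of $\Dqc(Y \Ltimes_R T)$, and we call its objects \emph{kernels}. Composing with pullback along $T' \to T$ sends a kernel $\cF$ to its derived pullback $\cF_{T'}$. Precomposing with pullback along $Y \to Y_1$ sends $\cF$ to its pushforward.

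The heart of $\Dqc(Y \Ltimes_R T)$ is the category of quasi-coherent sheaves on the ordinary fiber product $Y_T := Y \times_R T$. Pushforward along the closed immersion $\iota : Y \Ltimes_R T \to \bP^n_T$ is $t$-exact and conservative, and it commutes with derived base change in $T$.

\begin{lemma}
    \label{lem.Kernels}
    An object $\cF \in \Dqc(Y \Ltimes_R T)$ is a kernel if and only if $\iota_*\cF$ is perfect. In particular, we have the following.
    \begin{enumerate}
        \item A finitely presented sheaf on $Y_T$ that is flat over $T$ is a kernel.
        \item If $T$ is the spectrum of a regular ring or of a valuation ring, then the kernels are exactly the bounded complexes with finitely presented cohomology sheaves.
    \end{enumerate}
\end{lemma}
\begin{proof}
    The sheaves $\cO_Y(i)$ generate $\Perf Y$ as a thick subcategory. So $\cF$ is a kernel if and only if $(\iota_*\cF)(i)$ has perfect pushforward to $T$ for all $i$. By Beilinson's resolution of the diagonal, this says that $\iota_*\cF$ is perfect. Part (1) follows because a finitely presented $T$-flat sheaf on a smooth $T$-scheme is perfect. Part (2) is clear for regular rings. If $V$ is a valuation ring, a finitely generated $V[x_1,\dots,x_n]$-module that is flat over $V$ is finitely presented \cite[I.3.4.6]{RG71}. Hence $V[x_1,\dots,x_n]$ is coherent, and the first syzygy of a finitely presented module is finitely presented and $V$-flat, so perfect. This gives (2).
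\end{proof}

\subsection{Localizing invariants}

A \emph{localizing invariant} over $R$ is a functor $E$ from small idempotent complete stable $R$-linear $\infty$-categories to spectra that takes exact sequences to fiber sequences. We do not ask that it preserve filtered colimits. We write $E(T) = E(\Perf T)$. This presheaf satisfies Nisnevich descent \cite[Appendix A]{CMNN20}.

Let $K$ denote connective $K$-theory and let $\map$ denote mapping spectra. There are maps
\begin{equation}
    \label{eq.KAction}
    \Sigma^\infty_+ \Map(\cA,\cB) \to K(\Fun_R(\cA,\cB)) \to \map(E(\cA),E(\cB)),
\end{equation}
natural in $\cA$ and $\cB$, whose composition is given by the functoriality of $E$; see \cite{BGT13,HSS17}. Indeed, let $S^{(m)}_\bullet$ be the $m$-fold Waldhausen construction. The realization of $\Map(\cA,S^{(m)}_\bullet\cB)$ is the $m$th space of $K(\Fun_R(\cA,\cB))$, while additivity gives $|E(S^{(m)}_\bullet\cB)| \simeq \Sigma^m E(\cB)$.

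We write $\HH$ for Hochschild homology relative to $R$, formed with derived tensor products. It is a localizing invariant with values in $D(R)$. The map it assigns to a functor depends only on the class of the functor in $K_0(\Fun_R(\cA,\cB))$, and it is additive in that class. For an $R$-algebra $\Lambda$, not necessarily commutative, $\HH(\Perf \Lambda)$ is the cyclic bar construction of $\Lambda$, and so it lies in $D^{\leq 0}(R)$. For commutative $A$ there are natural maps $A \to \HH(A) \to A$ composing to the identity. By Zariski descent we obtain maps
\begin{equation}
    \label{eq.Retract}
    \RG(T,\cO_T) \xrightarrow{s} \HH(T) \xrightarrow{\epsilon} \RG(T,\cO_T),
\end{equation}
natural in $T \in \Sch_R$, with $\epsilon s = \mathrm{id}$.

\subsection{The cdh topology}

An \emph{abstract blowup square} in $\Sch_R$ consists of a closed subscheme $Z \subseteq Y$, a proper map $\widetilde Y \to Y$ that is an isomorphism over $Y \setminus Z$, and $\widetilde Z = Z \times_Y \widetilde Y$. A presheaf of spectra on $\Sch_R$ is a \emph{cdh sheaf} if it is a Nisnevich sheaf and takes these squares to cartesian squares. We write $L_{\cdh}$ for the sheafification. The \emph{stalk} of a presheaf $F$ at an $R$-algebra $V$ is the colimit of $F(T)$ over all maps $\Spec V \to T$ with $T \in \Sch_R$.

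We recall two facts.

\begin{theorem}
    \label{thm.SheafFacts}
    Suppose $R$ has finite Krull dimension and $F$ is a presheaf of spectra on $\Sch_R$.
    \begin{enumerate}
        \item $L_{\cdh}F = 0$ if and only if the stalk of $F$ at every henselian valuation ring over $R$ is zero. \textup{(\cite{Voe10,GK15}, see also \cite[Section 2.4]{EHIK21})}
        \item If $F$ is a Nisnevich sheaf and $\cA_t$ is the Nisnevich sheafification of $\pi_tF$, then there is a natural convergent spectral sequence $H^s_{\Nis}(T,\cA_t) \Rightarrow \pi_{t-s}F(T)$, concentrated in $0 \leq s \leq \dim T$. \textup{(\cite[Section 3]{CM21})}
    \end{enumerate}
\end{theorem}

\section{Traces and blowups}

Suppose $Y$ is projective and $T \in \Sch_R$. For a kernel $\cF \in \cK(Y,T)$, define
\[
    \tr_{\cF} : \RG(Y,\cO_Y) \xrightarrow{s} \HH(Y) \xrightarrow{\HH(\cF)} \HH(T) \xrightarrow{\epsilon} \RG(T,\cO_T).
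\]
This map in $D(R)$ is additive in exact triangles of kernels. By the naturality of \eqref{eq.Retract}, we have $\tr_{\cF_{T'}} = g^* \circ \tr_{\cF}$ for every $g : T' \to T$, and the identity functor of $\Perf Y$ induces the identity.

\begin{lemma}
    \label{lem.DivisorsActByZero}
    Suppose $T$ is integral, $i : D \to T$ is an effective Cartier divisor, and $\cG$ is a coherent sheaf on $Y_D$ that is flat over $D$. Then $\cG$, viewed as a sheaf on $Y_T$, lies in $\cK(Y,T)$, and $\tr_{\cG} = 0$.
\end{lemma}
\begin{proof}
    By Lemma \ref{lem.Kernels}, $\cG$ defines a functor $\Perf Y \to \Perf D$. Viewed on $Y_T$, it defines the composition of this functor with $i_* : \Perf D \to \Perf T$. So it suffices to show that $\epsilon \circ \HH(i_*) : \HH(D) \to \RG(T,\cO_T)$ is zero.

    Since $i_*$ commutes with restriction to open sets, this map comes from a natural transformation $\HH(D \cap W) \to \cO_T(W)$ of diagrams indexed by the affine open sets $W \subseteq T$. The source lies in $D^{\leq 0}$ and the target is concentrated in degree $0$. Hence the transformation is determined, up to homotopy, by the maps $\cO_D(D \cap W) \to \cO_T(W)$ on $H^0$. These are compatible with restriction to a nonempty affine open subset of $W \setminus D$, and so they vanish because $T$ is integral.
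\end{proof}

The next lemma reduces arbitrary sheaves to those just considered. It is used in the proofs of both main theorems.

\begin{lemma}
    \label{lem.Filtration}
    Suppose $T$ is an integral Noetherian scheme and $\cH$ is a coherent sheaf on $\bP^n_T$. There is a blowup $T' \to T$ such that the ordinary pullback of $\cH$ to $\bP^n_{T'}$ has a finite filtration by coherent subsheaves in which each graded piece is either
    \begin{enumerate}
        \item flat over $T'$, or
        \item a sheaf on $\bP^n_D$ that is flat over $D$, for some effective Cartier divisor $D \subseteq T'$.
    \end{enumerate}
    If $\cH$ vanishes over a dense open set $U \subseteq T$, then we may take the blowup to be $U$-admissible and all pieces to be of type $(2)$.
\end{lemma}
\begin{proof}
    After twisting, $\cH$ is the sheaf associated to a graded $\cO_T[x_0,\dots,x_n]$-module $M = \bigoplus_{m \geq 0} M_m$ generated by the coherent sheaf $M_0$. Taking for $M_m$ the pushforwards of the twists of $\cH$, we may assume that $M|_U = 0$ in the situation of the last sentence. Fix $r$ so that $M_0$ is locally generated by $r$ elements. We prove the statement for all such pairs $(T,M)$, with $n$ and $r$ fixed, and with flatness meaning that every homogeneous component is locally free.

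    For $t \in T$, let $h_t$ be the Hilbert function of $M \otimes k(t)$. It is the Hilbert function of a quotient of $k(t)[x_0,\dots,x_n]^r$.

    \begin{claim}
        The Hilbert functions of graded quotients of $k[x_0,\dots,x_n]^r$, as $k$ runs over all fields, are well ordered by the lexicographic order.
    \end{claim}
    \begin{proof}[Proof of claim]
        Passing to initial submodules, each of them is the Hilbert function of a direct sum of $r$ quotients by monomial ideals. Antichains of monomial ideals are finite \cite{Mac01} and ascending chains stabilize. So every infinite sequence of monomial ideals has an infinite weakly descending subsequence. Applying this $r$ times, every infinite sequence of our Hilbert functions has an infinite pointwise nondecreasing subsequence. Hence no infinite sequence is strictly decreasing.
    \end{proof}

    By generic freeness and Noetherian induction, only finitely many $h_t$ occur. We induct on their lexicographic maximum $h$. Set
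    \[
        \cI := \sum_{m \geq 0} \Fitt_{h(m)-1}(M_m) \subseteq \cO_T,
    \]
    where $\Fitt_{-1} = 0$, and let $Z$ be the closed subscheme defined by $\cI$. A point $t$ lies in $Z$ if and only if $h_t(m) \geq h(m)$ for all $m$. By maximality, this means that $h_t = h$. At such a point $M_m$ has a minimal presentation with $h(m)$ generators, and $\Fitt_{h(m)-1}(M_m)$ is generated by the entries of the presentation matrix. Therefore every $M_m|_Z$ is locally free over $Z$.

    If $\cI = 0$, we are done. Note that if $M|_U = 0$ and $M \neq 0$, then $Z \cap U = \emptyset$; in particular $\cI \neq 0$. Now suppose $\cI \neq 0$. Let $T_1 \to T$ be the blowup of $\cI$, let $D$ be the exceptional divisor, and let $M'$ be the pullback of $M$. Consider the exact sequence
    \begin{equation}
        \label{eq.Peel}
        0 \to N \to M' \to M'|_D \to 0, \qquad N := \cI M'.
    \end{equation}
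    The components of $M'|_D$ are locally free over $D$. If $a$ is a local equation of $D$, multiplication by $a$ gives a surjection $M' \to N$. So $N$ is generated in degree $0$, locally by $r$ elements, and its Hilbert functions are pointwise at most those of $M'$.

    We check that the Hilbert function of $N$ at each $t \in T_1$ is strictly less than $h$. If $t \notin D$, this already holds for $M'$. Suppose $t \in D$ and work in $\cO_{T_1,t}$. The principal ideal $(a)$ is the sum of the ideals $\Fitt_{h(m)-1}(M'_m)$, so it equals one of them. For that $m$, the minimal presentation matrix of $M'_m$ has the form $a\psi$, where $\psi$ has a unit entry. Since $N_m = aM'_m$ is a quotient of the cokernel of $\psi$, it needs fewer than $h(m)$ generators, as required.

    By induction there is a blowup $T' \to T_1$ on which the pullback of $N$ has a filtration of the desired kind. The divisor $D$ pulls back to a Cartier divisor on $T'$, so $\Tor_1^{\cO_{T_1}}(M'|_D,\cO_{T'}) = 0$. Thus \eqref{eq.Peel} stays exact on $T'$, and its last term supplies one more piece of type (2).
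\end{proof}

\begin{proposition}
    \label{prop.TorsionKernels}
    Suppose $Y$ is projective, $T \in \Sch_R$ is integral, and $\cF \in \cK(Y,T)$ vanishes over a dense open set $U \subseteq T$. Then there is a $U$-admissible blowup $g : T' \to T$ with $g^* \circ \tr_{\cF} = 0$.
\end{proposition}
\begin{proof}
    The perfect complex $\iota_*\cF$ has finite Tor amplitude over $T$, say contained in $[a,b]$. We induct on $b-a$. If $b < a$, then $\cF = 0$.

    Suppose $b \geq a$. Derived pullback to a blowup of $T$ preserves the bound on the Tor amplitude, and it changes the top cohomology sheaf $\cH := \cH^b(\cF)$ by ordinary pullback. So by Lemma \ref{lem.Filtration} we may assume that $\cH$ has a finite filtration with pieces of type (2). These pieces are subquotients of $\cH$, and so they are sheaves on $Y_T$. By Lemma \ref{lem.DivisorsActByZero} and additivity, $\cH$ is a kernel and $\tr_{\cH} = 0$. Also, $\cH$ has Tor amplitude in $[-1,0]$ over $T$.

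    Set $\cF_1 := \tau_{\leq b-1}\cF$. The triangle
    \[
        \cH[-b-1] \to \cF_1 \to \cF \xrightarrow{+1}
    \]
    shows that $\cF_1$ is a kernel, that it vanishes over $U$, and that $\tr_{\cF_1} = \tr_{\cF}$. The first term has Tor amplitude in $[b,b+1]$, so that of $\cF_1$ is bounded below by $a$. As $\cF_1 \in D^{\leq b-1}$, its Tor amplitude lies in $[a,b-1]$, and we conclude by induction.
\end{proof}

\begin{definition}
    \label{def.NCR}
    A \emph{noncommutative resolution} of a Noetherian domain $R$ is a module-finite $R$-algebra $\Lambda$ such that $\Lambda \otimes_R \Frac R$ is a matrix algebra $M_r(\Frac R)$ with $r \geq 1$, and every finitely generated right $\Lambda$-module has finite projective dimension.
\end{definition}

A regular domain is a noncommutative resolution of itself. The definition also includes the one in \cite{DITV15}, where $\Lambda$ is the endomorphism ring of a faithful finitely generated module and has finite global dimension.

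\begin{theorem}
    \label{thm.Blowups}
    Suppose $R$ is a Noetherian normal domain with a noncommutative resolution $\Lambda$, and $\pi : Y \to \Spec R$ is proper and birational. Then there are a proper birational map $g : Y' \to Y$ and a map $\rho$ in $D(R)$ such that $g^*$ is the composition
    \[
        \RG(Y,\cO_Y) \xrightarrow{\rho} R \to \RG(Y',\cO_{Y'}),
    \]
    where the second map is the natural one. If $R$ is regular and $\pi$ is an isomorphism over a dense open set $U$, then $g$ may be chosen to be an isomorphism over $U$.
\end{theorem}
\begin{proof}
    Choose a finitely generated left $\Lambda$-submodule $M \subseteq (\Frac R)^r$ that spans. Choose a dense open set $U \subseteq \Spec R$ over which $\pi$ is an isomorphism, $M$ is locally free, and $\Lambda$ is the endomorphism algebra of $M$. In the regular case take $\Lambda = M = R$ and the given $U$.

    We may replace $Y$ by a model that dominates it. So we may assume that $\pi$ is a $U$-admissible blowup and that $\cV := \pi^*M/(\text{torsion})$ is locally free \cite{RG71}. The algebra $\Lambda$ acts on $\cV$. Writing $\Perf\Lambda$ for perfect complexes of right modules, we have adjoint $R$-linear functors
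    \[
        (-)\Lotimes_\Lambda \cV : \Perf \Lambda \to \Perf Y
        \quad\text{and}\quad
        \mathbf{R}\!\Hom_Y(\cV,-) : \Perf Y \to \Perf \Lambda.
    \]
    The second one does land in $\Perf\Lambda$. Its values have bounded finitely generated cohomology because $\pi$ is proper, and such complexes are perfect by the hypothesis on $\Lambda$.

    Let $\cF_0 \in \cK(Y,Y)$ be the composite functor $\Perf Y \to \Perf \Lambda \to \Perf Y$. By Morita theory, the counit $\cF_0 \to \mathrm{id}$ is an equivalence over $U$. Its fiber is therefore a kernel that vanishes over $U$. Proposition \ref{prop.TorsionKernels} and additivity give a $U$-admissible blowup $g : Y' \to Y$ with
    \[
        g^* = g^* \circ \tr_{\mathrm{id}} = g^* \circ \tr_{\cF_0}.
    \]
    The map on the right factors through $\HH(\Perf\Lambda)$, which lies in $D^{\leq 0}(R)$. Any map from this complex to $\RG(Y',\cO_{Y'})$ factors through $\tau_{\leq 0}\RG(Y',\cO_{Y'}) = \Gamma(Y',\cO_{Y'})$. This ring equals $R$ because $R$ is normal.
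\end{proof}

For an integral Noetherian scheme $X$, the cohomology of its Riemann-Zariski space is
\[
    \RG(\RZ(X),\cO) = \colim_{Y \to X} \RG(Y,\cO_Y),
\]
where $Y \to X$ runs over the proper birational maps or, cofinally, over the blowups.

\begin{corollary}
    \label{cor.Blowups}
    Suppose $R$ is a Noetherian normal domain with a noncommutative resolution, for instance a regular domain.
    \begin{enumerate}
        \item We have $\RG(\RZ(\Spec R),\cO) \cong R$. Moreover, $R$ is a birational derived splinter: the map $R \to \RG(Y,\cO_Y)$ splits for every proper birational $Y \to \Spec R$.
        \item If $\widetilde X \to X$ is a proper birational map of integral Noetherian schemes and $\widetilde X$ is regular, then $\RG(\widetilde X,\cO_{\widetilde X}) \cong \RG(\RZ(X),\cO)$.
        \item If $Y \to \Spec R$ is proper birational and $Y$ is regular, then $\RG(Y,\cO_Y) \cong R$. In particular, if $R$ is essentially of finite type over a field of characteristic zero, then it has rational singularities.
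    \end{enumerate}
\end{corollary}
\begin{proof}
    The first assertion of (1) is immediate from Theorem \ref{thm.Blowups}. Taking $H^0$ in that theorem shows that $\rho$ is a splitting.

    For (2), the models of $\widetilde X$ are cofinal among those of $X$, so we may assume $X = \widetilde X$. Every blowup of an affine open subset of $X$ extends to a blowup of $X$. Hence (1) shows that $\cO_X \to \colim \mathbf{R}\pi_*\cO_Y$ is an isomorphism, where $\pi$ runs over the blowups of $X$. Now apply $\RG(X,-)$, which commutes with this filtered colimit. Part (3) follows from (1) and (2).
\end{proof}

\begin{remark}
    By (1) and \cite[Corollary A]{MMRS26}, a normal domain with a noncommutative resolution satisfies the full Brian\c{c}on-Skoda containment $\overline{J^{n+k-1}} \subseteq J^k$ for all $n$-generated ideals $J$, in every characteristic. By (2), if a ring $R$ as in \cite{Sch26} is a domain with one resolution, then the factorization of $R \to B_R$ through that resolution is a factorization through $\RG(\RZ(\Spec R),\cO)$. It thus gives compatible factorizations through all proper birational $Y$.
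\end{remark}

\section{Localizing invariants and cdh descent}
\label{sec.Cdh}

In this section $R$ is regular of finite Krull dimension, $X = \Spec R$, and $E$ is a localizing invariant over $R$. Kernels that pass through divisors need not act by zero on $E$. We therefore work with finite diagrams of projective schemes, and with the whole $K$-theory spectrum of $\cK(Y,T)$.

For a projective $R$-scheme $Y$, let $h_Y := \Sigma^\infty_+\Hom_R(-,Y)$, a presheaf of spectra on $\Sch_R$. Let $\cP$ be the stable subcategory of presheaves generated by the $h_Y$. It is the free stable $\infty$-category on the category of projective $R$-schemes. Let $\cN \subseteq \cP$ be the stable subcategory generated by $h_\emptyset$ and by the total cofibers of abstract blowup squares of projective $R$-schemes. Every $N \in \cN$ satisfies $L_{\cdh}N = 0$.

Define presheaves $G_Y$ on $\Sch_R$ by
\[
    G_Y(T) := K(\cK(Y,T)).
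\]
They are covariant in $Y$. By \eqref{eq.KAction} we have maps $\delta_Y : h_Y \to G_Y$ and $E(Y) \to \map(G_Y,E)$, natural in $Y$, and the second is a section of composition with $\delta_Y$. All of this extends uniquely to $\cP$ by exactness. Thus we obtain an exact functor $C \mapsto G_C$ on $\cP$, natural maps $\delta_C : C \to G_C$, and a natural additive operation sending $\alpha : C \to E$ to $\widetilde\alpha : G_C \to E$. For every $e : C' \to C$ they satisfy
\begin{equation}
    \label{eq.Extension}
    \widetilde\alpha \circ \delta_C = \alpha
    \qquad\text{and}\qquad
    \widetilde{\alpha \circ e} = \widetilde\alpha \circ G_e.
\end{equation}

\begin{lemma}
    \label{lem.Continuity}
    Suppose $Y$ is projective and $V$ is a valuation ring over $R$. The stalk of $G_Y$ at $V$ is $K(\cK(Y,\Spec V))$.
\end{lemma}
\begin{proof}
    The stalk is the colimit over the finitely generated $R$-subalgebras $A \subseteq V$. As $K$-theory commutes with filtered colimits, it suffices to show that $\colim_A \cK(Y,\Spec A) \to \cK(Y,\Spec V)$ is an equivalence.

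    Take $\cF,\cG \in \cK(Y,\Spec A_0)$. For $A \supseteq A_0$, maps $\cF_A \to \cG_A$ are the same as maps $\cF \to \cG \Lotimes_{A_0} A$. The complex $\cF$ has bounded coherent cohomology on the Noetherian derived scheme $Y \Ltimes_R \Spec A_0$, so it is pseudo-coherent. The complexes $\cG \Lotimes_{A_0} A$ are uniformly bounded, since $\cG$ has finite Tor amplitude over $A_0$. Hence maps out of $\cF$ commute with their filtered colimit, and our functor is fully faithful.

    By Lemma \ref{lem.Kernels}(2), it remains to show that every finitely presented sheaf $\cH$ on $Y_V$ is in the image. Descend $\cH$ to a coherent sheaf $\cH_0$ on $Y_{A_0}$ for some $A_0$, and let $T' \to \Spec A_0$ be the blowup given by Lemma \ref{lem.Filtration}. The dominant map $\Spec V \to \Spec A_0$ lifts to $T'$, and it factors through an affine open set $\Spec A$ with $A \subseteq V$. The graded pieces of the ordinary pullback $\cH_1$ of $\cH_0$ to $Y_A$ are kernels, by Lemmas \ref{lem.Kernels} and \ref{lem.DivisorsActByZero}. They have no higher $\Tor$ with $V$ over $A$. So $\cH_1$ is a kernel whose derived pullback is $\cH$.
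\end{proof}

The next lemma is the only place where we use that $R$ is regular.

\begin{lemma}
    \label{lem.GDescent}
    If $N \in \cN$, then $G_N(X) = 0$ and $L_{\cdh}G_N = 0$.
\end{lemma}
\begin{proof}
    Let $A$ be either $R$ or a valuation ring over $R$. We have $G_\emptyset = 0$. So by Lemma \ref{lem.Continuity} and Theorem \ref{thm.SheafFacts}(1), it suffices to show that $Y \mapsto K(\cK(Y,\Spec A))$ takes abstract blowup squares of projective $R$-schemes to cocartesian squares.

    For $W \in \Sch_R$, let $\mathcal{D}(W) \subseteq \Dqc(W \Ltimes_R \Spec A)$ consist of the bounded complexes with finitely presented cohomology. For projective $W$ this is $\cK(W,\Spec A)$, by Lemma \ref{lem.Kernels}(2). The scheme $W_A$ has coherent structure sheaf, so $\mathcal{D}(W)$ has a bounded $t$-structure whose heart is the abelian category $\Coh(W_A)$ of finitely presented sheaves. By the theorem of the heart \cite{Bar15}, $K(\mathcal{D}(W)) \simeq K(\Coh(W_A))$.

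    Let $Z \subseteq Y$ be a closed subscheme. The open set $(Y \setminus Z)_A$ is quasi-compact, so $\Coh((Y\setminus Z)_A)$ is the quotient of $\Coh(Y_A)$ by the Serre subcategory of sheaves supported on $Z_A$. Each such sheaf is killed by a power of the finitely generated ideal of $Z_A$. Quillen's localization and d\'evissage theorems \cite[Section 5]{Qui73} therefore give a cofiber sequence
    \[
        K(\mathcal{D}(Z)) \to K(\mathcal{D}(Y)) \to K(\mathcal{D}(Y \setminus Z)).
    \]
    For an abstract blowup square, pushforward maps the sequence of $(\widetilde Y,\widetilde Z)$ to that of $(Y,Z)$. It is an equivalence on the third terms, and the lemma follows.
\end{proof}

The cdh topology also involves Nisnevich covers, which are not projective. The following lemma allows us to ignore them.

\begin{lemma}
    \label{lem.ProjectiveSuffices}
    Suppose $\Phi$ is a Nisnevich sheaf of spectra on $\Sch_R$ with $L_{\cdh}\Phi = 0$. Then every map $h_X \to \Phi$ factors through an object of $\cN$.
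\end{lemma}
\begin{proof}
    For an integral projective $R$-scheme $Y$ and a presheaf $F$, set $F(\RZ(Y)) := \colim F(Y')$, where $Y'$ runs over the blowups of $Y$.

    \begin{claim}
        \label{clm.VanishingOnRZ}
        We have $\Phi(\RZ(Y)) = 0$.
    \end{claim}
    \begin{proof}[Proof of claim]
        Let $\cA$ be one of the Nisnevich sheaves $\cA_t$ attached to $\Phi$. Its stalks at henselian valuation rings vanish, by Theorem \ref{thm.SheafFacts}(1). Since $\dim Y' \leq \dim Y$, by Theorem \ref{thm.SheafFacts}(2) it suffices to show that each class in $H^s_{\Nis}(Y',\cA)$ dies on a further blowup. We may rename $Y'$ as $Y$. By Verdier's hypercovering theorem, the class is represented by a section $a \in \cA(W)$, where $W \to Y$ is \'etale and is a term of a Nisnevich hypercover. So it suffices to find a blowup $Y'$ such that $a$ vanishes on $W' := W \times_Y Y'$.

        Let $S_{Y'} \subseteq W'$ be the set of points $w$ such that $a$ is nonzero in the stalk of $\cA$ at $\cO^h_{W',w}$. If $a$ vanishes on a Nisnevich neighborhood of $w$, then that neighborhood has a section over a dense open subset of $\overline{\{w\}}$. Hence $S_{Y'}$ is closed in the constructible topology, and so it is compact Hausdorff. These sets form an inverse system. If none were empty, there would be a compatible family of points $w \in S_{Y'}$, with images $y \in Y'$. The ring $\colim \cO_{Y',y}$ is a valuation ring, and $\colim \cO^h_{W',w}$ is the henselization of an essentially \'etale local algebra over it. The latter is thus a henselian valuation ring. So $a$ vanishes in its stalk, and hence at a finite stage, which is a contradiction. Therefore some $S_{Y'}$ is empty, and then $a|_{W'} = 0$.
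    \end{proof}

    Now restrict all presheaves to projective $R$-schemes. This does not change maps out of objects of $\cP$. The objects of $\cN$ are compact, so Bousfield localization gives a cofiber sequence
    \[
        \Phi' \to \Phi \to \Psi
    \]
    in which $\Phi'$ is a filtered colimit of objects of $\cN$, while $\Psi(\emptyset) = 0$ and $\Psi$ takes abstract blowup squares to cartesian squares. As $h_X$ is compact, it suffices to prove that $\Psi = 0$.

    Suppose $Y$ is integral with function field $k$. For projective $W$, the colimit of $\Hom_R(Y',W)$ over the blowups of $Y$ is the set $W(k)$. The functor $W \mapsto W(k)$ takes $\emptyset$ to $\emptyset$, and it takes abstract blowup squares to pushouts of sets along injections. Hence $N(\RZ(Y)) = 0$ for all $N \in \cN$, and so $\Phi'(\RZ(Y)) = 0$. With Claim \ref{clm.VanishingOnRZ}, this gives $\Psi(\RZ(Y)) = 0$.

    We show that $\Psi(Y) = 0$ for all projective $Y$ by induction on $\dim Y$. The inclusion $Y_{\mathrm{red}} \subseteq Y$ and a cover by two closed subschemes give abstract blowup squares. By induction on the number of components, we may therefore assume that $Y$ is integral. The center and the exceptional divisor of a blowup $Y' \to Y$ have dimension less than $\dim Y$. So $\Psi(Y) \simeq \Psi(Y')$ for every blowup, and thus $\Psi(Y) \simeq \Psi(\RZ(Y)) = 0$.
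\end{proof}

\begin{theorem}
    \label{thm.Cdh}
    With notation as at the start of the section, $E(X) \to (L_{\cdh}E)(X)$ is an equivalence.
\end{theorem}
\begin{proof}
    Let $\lambda : E \to L_{\cdh}E$ be the natural map. Its fiber and cofiber satisfy the hypotheses of Lemma \ref{lem.ProjectiveSuffices}. As shifts of $E$ are localizing invariants, it suffices to show that $\lambda$ is bijective on $\pi_0$ at $X$.

    Call a map $e : C \to h_X$ in $\cP$ a \emph{cover} if its cofiber lies in $\cN$. Given a cover, Lemma \ref{lem.GDescent} shows that $G_e : G_C \to G_X$ is an equivalence on sections over $X$, and also after applying $L_{\cdh}$. The first property gives a map
    \[
        u : h_X \to G_C \qquad\text{with}\qquad G_e \circ u = \delta_X.
    \]
    Then $G_e \circ u \circ e = \delta_X \circ e = G_e \circ \delta_C$. So the second property gives
    \begin{equation}
        \label{eq.Diagonal}
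        L_{\cdh}(u \circ e) = L_{\cdh}(\delta_C).
    \end{equation}

    For injectivity, suppose $\gamma : h_X \to E$ satisfies $\lambda \circ \gamma = 0$. Then $\gamma$ lifts to the fiber of $\lambda$, so it factors through an object of $\cN$ by Lemma \ref{lem.ProjectiveSuffices}. Thus $\gamma \circ e = 0$ for some cover $e$. By \eqref{eq.Extension},
    \[
        \gamma = \widetilde\gamma \circ \delta_X = \widetilde\gamma \circ G_e \circ u = \widetilde{\gamma \circ e} \circ u = 0.
    \]

    For surjectivity, take $\beta : h_X \to L_{\cdh}E$. Applying Lemma \ref{lem.ProjectiveSuffices} to the cofiber of $\lambda$, we find a cover $e : C \to h_X$ and a map $\alpha : C \to E$ with $\lambda \circ \alpha = \beta \circ e$. Set $\gamma := \widetilde\alpha \circ u : h_X \to E$. The map $\lambda \circ \widetilde\alpha$ has a cdh sheaf as its target. So \eqref{eq.Diagonal} and \eqref{eq.Extension} give
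    \[
        \lambda \circ \gamma \circ e = \lambda \circ \widetilde\alpha \circ u \circ e = \lambda \circ \widetilde\alpha \circ \delta_C = \lambda \circ \alpha = \beta \circ e.
    \]
    Since $L_{\cdh}(e)$ is an equivalence, $\lambda \circ \gamma = \beta$.
\end{proof}

\begin{corollary}
    \label{cor.Cdh}
    Suppose $S$ is a regular Noetherian scheme of finite dimension. Then $E(S) \simeq (L_{\cdh}E)(S)$ for every localizing invariant $E$ over $\mathbb{Z}$, and
    \[
        \RG(S,\cO_S) \cong \RG_{\cdh}(S,\cO).
    \]
\end{corollary}
\begin{proof}
    In each statement both sides satisfy Zariski descent, so we may assume that $S = \Spec R$. The first statement is Theorem \ref{thm.Cdh} for the restriction of $E$ to $R$-linear categories. For the second, the presheaf $\RG(-,\cO)$ on $\Sch_R$ has cdh sheafification $\RG_{\cdh}(-,\cO)$, and it is a retract of $\HH$ by \eqref{eq.Retract}. Apply Theorem \ref{thm.Cdh} to $\HH$.
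\end{proof}

Resolution of singularities suggests two further statements, which we do not prove. Our method does not reach the first because a kernel need not respect the Hodge filtration on Hochschild homology. It does not reach the second because it needs a regular category through which to factor.

\begin{question}
    Do the Zariski and cdh cohomology of each derived exterior power $\bigwedge^j L_{-/\mathbb{Z}}$ of the cotangent complex agree on regular schemes of mixed characteristic? If $R$ is any excellent domain, are the modules $H^i(\RZ(\Spec R),\cO)$ finitely generated?
\end{question}

\end{document}
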